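\documentclass[12pt,oneside]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\id{\mathrm{id}}
\def\eps{\varepsilon}
\def\vp{\varphi}
\def\fh{\mathfrak h}

\title{On the robust transitivity of torus extensions\\ of Anosov systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every accessible torus extension of a transitive Anosov diffeomorphism or flow is robustly transitive in the $C^r$ topology, where $r$ depends only on the dimension of the center. The perturbations need not preserve a volume or the bundle structure. Examples include frame flows of closed hyperbolic $3$-manifolds and partially hyperbolic automorphisms of Heisenberg nilmanifolds.
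\end{abstract}

\tableofcontents

\section{Introduction and results}

A diffeomorphism is $C^r$ robustly transitive if every diffeomorphism $C^r$ close to it has a dense orbit. We study this property for partially hyperbolic systems that act isometrically along the center. The classical examples are compact group extensions of Anosov systems, such as frame flows and certain automorphisms of nilmanifolds.

Volume preserving perturbations of these systems are well understood. Brin \cite{Br} deduced transitivity from accessibility and recurrence. Stable ergodicity was proved for geodesic flows in \cite{GPS}, for accessible group extensions in \cite{BW}, and for many frame flows in \cite{BP}.

Without an invariant volume, recurrence itself is in doubt. The blenders of Bonatti and D\'\i az \cite{BD} give robust transitivity only after the center has been made hyperbolic somewhere. They yield open sets that accumulate on isometric examples but do not contain them; see also \cite{NP}, and \cite{CP} for recent $C^1$ generic results with one-dimensional center. Whether the isometric examples are themselves robustly transitive is an old question. It is raised for non-Anosov affine maps in \cite{HPS,GPS}, and for automorphisms of three-dimensional nilmanifolds in \cite{RHRHU}; the introduction of \cite{TZ} recounts the history. Shi \cite{Sh} showed that for these automorphisms the answer is negative in the $C^1$ topology. In the positive direction, Tsujii and Zhang \cite{TZ} recently proved $C^r$ robust topological mixing, for large $r$, for time-one maps of generic volume preserving Anosov flows in dimension three. There the center is one-dimensional.

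We answer the question, in the $C^r$ topology, for all accessible extensions by a torus. The center may have any dimension, and no genericity or pinching is assumed.

Let $M\to B$ be a smooth principal $\T^d$ bundle over a closed connected manifold. We write the action as $x\mapsto x+y$. By a \emph{torus extension} we mean a map $g:M\to M$ of one of two types:
\begin{itemize}
\item[(D)] a $C^\infty$ diffeomorphism that commutes with $\T^d$ and covers a transitive Anosov diffeomorphism of $B$;
\item[(F)] the time-one map of a $C^\infty$ flow $g_t$ that commutes with $\T^d$ and covers a transitive Anosov flow on $B$.
\end{itemize}
Such a map is partially hyperbolic. Its center has dimension $m=d$ in case (D) and $m=d+1$ in case (F).

\begin{theorem}\label{main}
For every $m\ge1$ there is an integer $r=r(m)$ with the following property. Every accessible torus extension $g$ with $m$-dimensional center has a neighborhood in $\mathrm{Diff}^r(M)$ in which every $f$ is transitive. Moreover, for such $f$ the forward orbit of every open disc in a strong unstable leaf is dense in $M$.
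\end{theorem}

By Shi's theorem, one cannot take $r=1$. Here are the main algebraic examples.

\begin{corollary}\label{cor}
The following maps are $C^r$ robustly transitive for some finite $r$.
\begin{itemize}
\item[(a)] The time-$t$ map, $t\ne0$, of any partially hyperbolic homogeneous flow on $\mathrm{PSL}_2(\C)/\Gamma$, where $\Gamma$ is a torsion-free cocompact lattice. This includes the frame flow of a closed oriented hyperbolic $3$-manifold. The same holds after any smooth time change that is invariant under the circle subgroup centralizing the flow.
\item[(b)] Any automorphism of a compact two-step nilmanifold $\mathcal N/\Gamma$ that is hyperbolic on $\mathcal N/[\mathcal N,\mathcal N]$ and has finite order on $[\mathcal N,\mathcal N]$. This includes all partially hyperbolic automorphisms of three-dimensional Heisenberg nilmanifolds.
\end{itemize}
\end{corollary}

Our setup resembles Dong's treatment of time changes \cite{Do}. There, each $su$-path of a homogeneous flow is transferred to the time-changed flow by sliding its vertices along the center, by an amount given by the periodic cycle functional of \cite{KK}. The sliding is then controlled through its Haar average and through a centre engulfing family of paths.

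We regard an arbitrary perturbation of $g$ as a reparametrization of the center leaves. This turns it into a skew product $F$ with torus fibers, whose fiber maps are nonlinear. Paths transfer from the unperturbed model to $F$, and the periodic cycle functional becomes a diffeomorphism $H_\gamma$ between fibers. An engulfing family then contains a loop whose holonomy is conjugate to a Diophantine translation. The main step is to show that forward orbits can imitate every path.\footnote{Models, perturbations, paths and passages are defined in \S\ref{SSmodel}, and holonomies in \S\ref{SShol}. A passage is a forward orbit segment with a short leg attached at each end.}

\begin{theorem}\label{approx}
Let $F$ be an $\eps$-perturbation of an accessible model, with $\eps$ small enough. For every path $\gamma$ and every $\delta>0$ there is a $\delta$-passage $\sigma$ of duration at least $1$, with the same endpoints as $\gamma$, such that $\|H_\sigma-H_\gamma\|_0\le\delta$.
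\end{theorem}

The proof is a bootstrap. Suppose that near every fiber some orbit segment returns with a fiber map that is the identity up to an error $\theta$. Cutting a step off such a segment imitates a step backward in time. With backward steps available, one can imitate stable and unstable holonomies, and so the Diophantine loop. After a change of coordinates, the error in this imitation reduces to its Haar average, which is a translation. Hence some power of the imitation is the identity up to an error $\theta^2$, and the argument can be repeated.

Two other ingredients have precedents. KAM theory was applied to $su$-holonomies by F.~Rodriguez Hertz \cite{RH}, in his work on stable ergodicity of toral automorphisms. Building better inverses out of approximate ones is the principle of the inverse-free Solovay--Kitaev algorithm \cite{BG}.

The proof uses that the fibers are compact and abelian. It does not cover frame flows with nonabelian structure group or Weyl chamber flows of higher rank. We do not prove topological mixing, and our value of $r$ is far from optimal.

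In \S\ref{SP} we fix notation and quote the results we need. In \S\ref{SR} we reduce the problem to skew products. In \S\ref{SH} we construct the holonomies and the Diophantine loop. Theorem \ref{approx} is proved in \S\ref{SA}, and Theorem \ref{main} and Corollary \ref{cor} in \S\ref{ST}.

\section{Preliminaries}\label{SP}

\subsection{Partial hyperbolicity}

A torus extension $g$ has an invariant splitting $E^s\oplus E^c\oplus E^u$. The bundle $E^c$ is tangent to a smooth foliation, formed by the orbits of $\T^d$ in case (D) and of $\R\times\T^d$ in case (F). The map $g$ is \emph{accessible} if any two points of $M$ are joined by finitely many arcs, each lying in a strong stable or a strong unstable leaf.

Since $g$ is isometric along the center, it is $r$-normally hyperbolic for every $r$. Fix a smooth complement to $E^c$. Its exponential images are small discs transverse to the center leaves, which we call normal discs.

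\begin{theorem}[{\cite[Theorems 6.1, 6.8, 7.1, 7.2]{HPS}}]\label{hps}
If $f$ is $C^r$ close to $g$, there is a homeomorphism $\fh$ of $M$ with the following properties. The point $\fh(x)$ lies on the normal disc at $x$. For every center leaf $\mathcal L$ of $g$, the set $\fh(\mathcal L)$ is tangent to $E^c_f$, and $f(\fh(\mathcal L))=\fh(g(\mathcal L))$. The restriction $\fh|_{\mathcal L}$ is $C^r$. As $f\to g$, the maps $\fh$ and $\bar f=\fh^{-1}f\fh$ tend to $\id$ and $g$, uniformly in the $C^r$ topology along leaves.
\end{theorem}

\subsection{Models, perturbations and paths}\label{SSmodel}

Let $\vp^t$ be a transitive Anosov diffeomorphism or flow on $B$. Throughout, times range over $\Z$ in the first case and over $\R$ in the second.

A \emph{stable leg} is an ordered pair of points in one strong stable leaf of $\vp$, and its size is their distance in that leaf. Unstable legs are defined in the same way. An \emph{orbit leg} is an orbit segment from $b$ to $\vp^tb$, with $t$ of either sign, and its size is $|t|$. A \emph{path} is a finite concatenation of legs, and a \emph{loop} is a closed path. A path has \emph{complexity} at most $L$ if it has at most $L$ legs, each of size at most $L$.

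There are $C_0\ge1$ and $\lambda>0$ with the following two properties. First, for $t\ge0$, the map $\vp^t$ multiplies the size of a stable leg by at most $C_0e^{-\lambda t}$, and $\vp^{-t}$ does the same to an unstable leg. Second, two points at a small distance $\rho$ are joined by an unstable leg, an orbit leg and a stable leg, in this order, of size at most $C_0\rho$. We call this the \emph{local product path}. It depends continuously on the two points, and in discrete time its orbit leg is trivial. In particular, any two points of $B$ are joined by a path of uniformly bounded complexity.

\begin{definition}
A $\rho$-passage of duration $t>0$ is a path made of an unstable leg of size at most $\rho$, an orbit leg of time $t$, and a stable leg of size at most $\rho$, in this order.
\end{definition}

A \emph{model} is a smooth lift $G^t$ of $\vp^t$ to a principal $\T^m$ bundle $E\to B$, commuting with $\T^m$. Legs lift to the strong leaves and the orbits of $G$. So each path $\gamma$ defines a $\T^m$-equivariant map $H^0_\gamma$ between the fibers over its endpoints. For a loop, $H^0_\gamma$ is a translation by some $\tau(\gamma)\in\T^m$. The model is \emph{accessible} if every element of $\T^m$ arises from a loop at some fixed base point $b_0$.

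A choice of origin identifies a fiber $E_b$ with $\T^m$. The $C^j$ distance between two maps $E_b\to E_c$ does not depend on the origins, and neither do bounds on derivatives.

\begin{definition}\label{pert}
Fix $\beta\in(0,1]$ and $C_*>0$, and let $\ell=\ell(m)$ be the integer chosen in \S\ref{SStor}. An $\eps$-perturbation of $G$ is a continuous action $F^t$ on $E$ covering $\vp^t$, whose fiber maps $F^t_b:E_b\to E_{\vp^tb}$ are $C^\ell$ diffeomorphisms, such that for $|t|\le1$:
\begin{itemize}
\item[(i)] $\|F^t_b-G^t_b\|_\ell\le\eps$;
\item[(ii)] in a fixed finite atlas of smooth trivializations, $(b,t)\mapsto F^t_b$ is $\beta$-H\"older with values in $C^\ell$, with constant $C_*$.
\end{itemize}
\end{definition}

Constants denoted by $C$ may depend on the model, on $\beta$ and on $C_*$. They never depend on the perturbation.

\subsection{Diffeomorphisms of the torus}\label{SStor}

Write $T_\omega(y)=y+\omega$ on $\T^m$, and $\|\cdot\|_j$ for the $C^j$ norm. Fix $\alpha\in\R^m$ and $c_\alpha>0$ such that
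\begin{equation}\label{dio}
\mathrm{dist}(n\cdot\alpha,\Z)\ge c_\alpha|n|^{-m}\qquad\text{for all } n\in\Z^m\setminus\{0\}.
\end{equation}
Set
$$N=4m+4,\qquad \eta=\frac1{20(3m+1)},\qquad k=2m+\frac{4N}{\eta}.$$

We use the classical KAM theorem with a counterterm.

\begin{theorem}[Arnold, Moser, Herman]\label{kam}
There are $k_1\ge k+1$ and $\delta_*>0$ such that every $h$ with $\|h-T_\alpha\|_{k_1}<\delta_*$ can be written as
$$h=T_\nu\circ\psi\circ T_\alpha\circ\psi^{-1}.$$
Here $\nu\in\R^m$ depends continuously on $h$, $|\nu|\le1$, and $\|\psi^{\pm1}-\id\|_{k+1}\le1$.
\end{theorem}

See \cite{Mo}, \cite[Annexe]{He} and \cite{Bo}. The theorem is often stated for $C^\infty$ maps, with $(\nu,\psi)$ a smooth tame function of $h$. That function is Lipschitz from a small $C^{k_1}$ ball to $\R^m\times C^{k+1}$ when $k_1$ is large, so the form above follows by density. We put $\ell=k_1+2$ and $r=\ell+3$. These integers depend only on $m$.

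For $R\ge1$ and $h=\id+v$, define
$$[h]_R=\max_{0\le j\le k}R^{1-j}\|D^jv\|_0 .$$
This is the $C^k$ distance to the identity of the rescaled map $y\mapsto Rh(y/R)$ of $\R^m$. It is unchanged under conjugation by a translation. The usual interpolation and composition inequalities (see \cite[II.2.2]{Ha}) give the following facts, with $c,C>0$ depending only on $m$.
\begin{itemize}
\item[(N1)] $[\id+v]_R\le C\max(R\|v\|_0,\,R^{1-k}\|v\|_k)$.
\item[(N2)] If $\sum_i[h_i]_R\le c$, then $[h_n\cdots h_1]_R\le2\sum_i[h_i]_R$.
\item[(N3)] Suppose that, after rescaling by $R$, the derivatives of $\psi^{\pm1}$ of orders $1,\dots,k+1$ are bounded by $\Lambda\ge1$. If $[h]_R\le1$, then $[\psi^{-1}h\psi]_R\le C\Lambda^C[h]_R$. Rescaling does not increase these derivatives.
\item[(N4)] If $\|v\|_1\le1$, $\|w\|_1\le c$ and $\psi=\id+w$, then
$\|\psi^{-1}\circ(T_\omega+v)\circ\psi-T_\omega\|_k\le C(\|v\|_k+\|w\|_k)$.
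\end{itemize}
For (N2), iterate the bound $[h'h]_R\le[h]_R+(1+C[h]_R)[h']_R$.

\section{Reduction to a skew product}\label{SR}

In this section $g$ is an accessible torus extension and $f$ is $C^r$ close to $g$. We prove the following.

\begin{proposition}\label{red}
There are an accessible model $G$ on a principal $\T^m$ bundle $E\to B$, and constants $\beta,C_*$, with the following property. Given $\eps>0$, every $f$ close enough to $g$ admits an $\eps$-perturbation $F$ of $G$, an open set $E_0\subset E$ and a continuous surjection $\Pi:E_0\to M$ such that:
\begin{itemize}
\item[(a)] if $e$ and $F^te$ lie in $E_0$ and $t\ge1$, then $\Pi(F^te)=f^n(\Pi e)$ for some $n\ge1$;
\item[(b)] let $e\in E_0$, and suppose that $d(F^{-t}e,F^{-t}e')\le\delta e^{-\beta\lambda t}$ for all $t\ge0$, with $\delta$ small. Then $\Pi e'$ lies in the strong unstable leaf of $\Pi e$, at a leaf distance that tends to $0$ with $\delta$.
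\end{itemize}
\end{proposition}

\subsection{Regularity of the leaf conjugacy}

By Theorem \ref{hps} we can write
$$\bar f(x)=g(x)+a(x)\ \text{ in case (D)},\qquad \bar f(x)=g_{1+a_0(x)}(x)+a_1(x)\ \text{ in case (F)}.$$
In case (F) put $a=(a_0,a_1)$. In both cases $a:M\to\R^m$, and its derivatives along center leaves, of orders $0,\dots,r$, tend uniformly to $0$ as $f\to g$. The next lemma is of a standard type; compare \cite{PSW}.

\begin{lemma}\label{holder}
The map $\fh$, the function $a$, and the derivatives of $a$ along center leaves up to order $r-1$ are H\"older. The exponents and constants are independent of $f$.
\end{lemma}

\begin{proof}
Let $d(x,x')=\delta$ be small. Write $x_j=\bar f^j(x)=g_{s_j}(x)+y_j$ with $|s_j|\le2|j|$, where $g_{s_j}=g^j$ in case (D). Put $x'_j=g_{s_j}(x')+y_j$, and let $P_j$ be the center plaque of $g$, of a fixed size, centered at $x'_j$. Then $\bar f(x'_j)$ is close to $x'_{j+1}$ inside $P_{j+1}$. Also $d(x_j,x'_j)\le Ce^{C|j|}\delta$.

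Since $\fh$ is close to the identity, $\fh(P_j)$ passes close to $f^j\fh(x)$ for all $|j|\le n$, where $n$ is a fixed small multiple of $\log(1/\delta)$. Being tangent to $E^c_f$, this plaque meets the small disc $\exp(E^s_f\oplus E^u_f)$ at $f^j\fh(x)$ in one point $\exp w_j$. The point $f(\exp w_j)$ lies on $\fh(P_{j+1})$, and it is $O(|w_j|^2)$ close to $\exp(Df\,w_j)$. Hence
$$w_{j+1}=Df\,w_j+O(|w_j|^2).$$
All the $w_j$ are small, and $Df$ is uniformly hyperbolic on $E^s_f\oplus E^u_f$. Therefore $|w_0|\le Ce^{-n/C}\le C\delta^{\beta_0}$ for a uniform $\beta_0\in(0,1)$.

So $\fh(x)$ is $C\delta^{\beta_0}$ close to $\fh(x'')$ for some $x''\in P_0$. Let $\mathrm{pr}_z$ be the projection along normal discs onto the plaque through $z$. It is jointly smooth in $z$ and its argument. Since $\mathrm{pr}_x\fh(x)=x$ and $\mathrm{pr}_{x'}\fh(x'')=x''$, we get $d(x'',x')\le C\delta^{\beta_0}$. As $\fh$ is Lipschitz on $P_0$, it follows that $d(\fh x,\fh x')\le C\delta^{\beta_0}$.

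The formula $\bar f(x)=\mathrm{pr}_{g(x)}(f\fh x)$ shows that $a$ is H\"older. The claim for its derivatives follows by interpolation with the uniform $C^r$ bound along leaves.
\end{proof}

\subsection{Construction of the skew product}

\begin{proof}[Proof of Proposition \ref{red}]
In case (D), take $E=E_0=M$, $G^1=g$, $F^1=\bar f$ and $\Pi=\fh$. The model is accessible, $F$ is an $\eps$-perturbation by Lemma \ref{holder}, and (a) is clear.

In case (F) the center leaves need not be compact, so we divide them by the action of $\bar f$. View $\R\times M$ as a bundle over $B$ with fiber $\R\times\T^d$, and define
$$\iota(s,x)=g_sx,\qquad S^t(s,x)=(s-t,g_tx),\qquad J(s,x)=(s+1,x),$$
$$\tilde f(s,x)=J(s,x)+a(g_sx).$$
Then $\iota S^t=\iota$, $\iota\tilde f=\bar f\iota$ and $S^t\tilde f=\tilde fS^t$.

Choose a smooth function $\chi$ that vanishes for $s\le1/4$ and equals $1$ for $s\ge3/4$. Put
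$$\Psi(s,x)=(s,x)+\chi(s)\,a(g_{s-1}x)\qquad\text{for } -\tfrac14\le s\le\tfrac54 .$$
For $|s|\le1/4$ we have $\Psi=\id$ and $\Psi J=\tilde f\Psi$. Extend $\Psi$ to $\R\times M$ by the second relation. On each fiber, $\Psi$ maps the fundamental domain $\{0\le s\le1\}$ of $J$ diffeomorphically onto a fundamental domain of $\tilde f$. So it is a $C^r$ diffeomorphism of each fiber. On $\{|s|\le5\}$ it is $C^r$ close to the identity along fibers.

The flows $S^t$ and $\tilde F^t=\Psi^{-1}S^t\Psi$ commute with $J$. They descend to flows $G^t$ and $F^t$ on the principal $\T^{d+1}$ bundle $E=(\R/\Z)\times M$. For $|t|\le1$ and $0\le s\le1$, the map $\tilde F^t$ is a composition of boundedly many maps built from $a$, $\chi$ and the flow $g_s$. So Lemma \ref{holder} shows that $F$ is an $\eps$-perturbation of $G$.

The model is accessible. Indeed, given $x\in M$ and $(s,y)\in\T^{d+1}$, follow the orbit leg of time $-s$, and then the projection of an $su$-path of $g$ from $g_{-s}x$ to $x+y$. Stable and unstable legs preserve the first coordinate, so this loop translates the fiber by $(s,y)$.

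The map $\tilde\Pi=\fh\iota\Psi$ satisfies
\begin{equation}\label{semi}
\tilde\Pi\tilde F^t=\tilde\Pi,\qquad\tilde\Pi J=f\tilde\Pi .
\end{equation}
Let $E_0=\{|s|<1/4\}$, regarded as a subset of both $E$ and $\R\times M$. Let $\Pi$ be the restriction of $\tilde\Pi$, so that $\Pi(s,x)=\fh(g_sx)$. If $F^te=e'$ with $e,e'\in E_0$, then $\tilde F^te=J^{-n}e'$ for some integer $n$. For $t\ge1$ the flow $\tilde F^t$ lowers the first coordinate by more than $1/2$, so $n\ge1$. Now (a) follows from \eqref{semi}.

For (b), we claim that in both cases
\begin{equation}\label{back}
d(f^{-n}\Pi e,f^{-n}\Pi e')\le C\big(\delta e^{-\beta\lambda n/3}\big)^{\beta_0}\qquad(n\ge0).
\end{equation}
In case (D) this follows from Lemma \ref{holder}. In case (F), the hypothesis of (b) lifts to $\tilde F$ by continuity in $t$. For $n\ge1$ choose $t_n\ge n/3$ such that $\tilde F^{-t_n}e$ has first coordinate $n$. Then $J^{-n}\tilde F^{-t_n}e$ and $J^{-n}\tilde F^{-t_n}e'$ lie in $E_0$, at distance at most $\delta e^{-\beta\lambda n/3}$. By \eqref{semi}, their images under $\Pi$ are the two points in \eqref{back}. The claim follows because $\Pi$ is H\"older.

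The rate in \eqref{back} is independent of $f$, whereas the rates of $Df$ along $E^c_f$ tend to zero as $f\to g$. Backward convergence faster than the center rates characterizes the local strong unstable leaf \cite[Theorem 6.1]{HPS}. This gives (b).
\end{proof}

\section{Preparatory results on holonomies}\label{SH}

In this section and the next, $G$ is an accessible model and $F$ is an $\eps$-perturbation with $\eps\le\eps_0$. The constant $\eps_0>0$ will be decreased finitely many times.

\subsection{Transfer of paths}\label{SShol}

Under composition, the $\ell$-jets of maps multiply as matrices. By Definition \ref{pert}(i), the matrices of the fiber maps with $|t|\le1$ are $C\eps$ close to the identity. Hence
\begin{equation}\label{growth}
\|D^jF^t_b\|_0\le Ce^{C\eps|t|}\qquad\text{for all $t$ and }1\le j\le\ell .
\end{equation}

For nearby $b,c\in B$, let $I_{b,c}:E_b\to E_c$ be parallel transport along the short geodesic, for a fixed smooth principal connection. For a stable leg $(b,c)$ define
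\begin{equation}\label{hol}
H_{(b,c)}=\lim_{t\to+\infty}(F^t_c)^{-1}\circ I_{\vp^tb,\vp^tc}\circ F^t_b .
\end{equation}
For an unstable leg take the limit as $t\to-\infty$. For an orbit leg of time $t$ take $F^t_b$. The \emph{holonomy} $H_\gamma$ of a path is the composition of the maps of its legs.

\begin{remark}
Suppose time is discrete and $F^1_b=G^1_b+u(b)$, with $u$ constant on fibers. For a stable leg, $H_{(b,c)}-H^0_{(b,c)}=\sum_{n\ge0}(u(\vp^nb)-u(\vp^nc))$. This is the periodic cycle functional, as in the correspondence of $su$-paths in \cite[\S4]{Do}.
\end{remark}

\begin{lemma}\label{holo}
The limits exist in $C^{k_1}$ and depend continuously on the leg. Moreover:
\begin{itemize}
\item[(i)] $H_{(c,c')}H_{(b,c)}=H_{(b,c')}$ for three points in one stable or unstable leaf, and $F^tH_{(b,c)}=H_{(\vp^tb,\vp^tc)}F^t$ for all $t$.
\item[(ii)] A leg from $b$ to $c$ of small size $\rho$ has holonomy $C\rho^\beta$ close to $I_{b,c}$ in $C^{k_1}$. So a loop with at most five such legs has holonomy $C\rho^\beta$ close to the identity.
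\item[(iii)] On paths of complexity at most $L$, the derivatives of $H_\gamma^{\pm1}$ of orders $1,\dots,k_1$ are bounded by a constant $C_L$. As $\eps\to0$, $\|H_\gamma-H^0_\gamma\|_{k_1}\to0$ uniformly on such paths.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a short stable leg, of size $\rho$, and let $H_t$ be the map under the limit in \eqref{hol}. For $0\le s\le1$ we have $H_{t+s}=F^{-t}(F^{-s}IF^s)F^t$. By Definition \ref{pert}(ii), the middle factor is $C(e^{-\lambda t}\rho)^\beta$ close in $C^{\ell-1}$ to $I_{\vp^tb,\vp^tc}$. With \eqref{growth}, this gives
$$\|H_{t+s}-H_t\|_{k_1}\le Ce^{C\eps t}e^{-\beta\lambda t}\rho^\beta .$$
Take $\eps_0$ so small that $C\eps_0\le\beta\lambda/2$. Then the convergence is exponential, uniformly in the leg and in $F$. This proves existence, continuity and (ii) for short stable legs. Unstable legs are symmetric, and (ii) for orbit legs follows from Definition \ref{pert}(ii).

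Equivariance in (i) is immediate from the definition, and it reduces long legs to short ones. The composition rule holds because $I_{c,c'}I_{b,c}$ and $I_{b,c'}$ differ by a translation of size at most a constant times the diameter of $\{b,c,c'\}$. Along the orbit this error decays exponentially, faster than the growth in \eqref{growth}.

Finally, for fixed $t$ the map $H_t$ tends to the corresponding map for $G$ as $\eps\to0$. Uniformity of the convergence in $t$ gives (iii).
\end{proof}

\subsection{A loop with Diophantine holonomy}

A \emph{family} of loops consists of loops at $b_0$ that have the same sequence of leg types and depend continuously on a parameter. Trivial legs are allowed. The next lemma is a form of centre engulfing; compare \cite{BW} and \cite[\S6]{Do}.

\begin{lemma}\label{engulf}
There is a family of loops $\gamma_z$, indexed by a compact cube $Z\subset\R^m$, with the following property. For every continuous $\nu:Z\to\R^m$ with $|\nu|\le1$, the map $z\mapsto\tau(\gamma_z)+\nu(z)$ sends $Z$ onto $\T^m$.
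\end{lemma}

\begin{proof}
Given a family $\gamma_s$, $0\le s\le1$, lift $s\mapsto\tau(\gamma_s)$ to $\R^m$. Call the difference of the endpoints of the lift the increment of the family. Let $V$ be the linear span of all increments. We first show that $V=\R^m$.

The paths starting at $b_0$ with a given sequence of leg types form a separable topological manifold. Two nearby loops are joined in this manifold by a small arc of paths, all ending near $b_0$. Closing these paths with local product paths gives a family of loops. Hence $\tau$ is locally constant on loops modulo $V+\Z^m$. There are countably many sequences of leg types, so the values of $\tau$ lie in countably many translates of the image of $V$ in $\T^m$. By accessibility, $V=\R^m$.

Choose families $\gamma^1_s,\dots,\gamma^m_s$ whose increments $v_1,\dots,v_m$ form a basis. Let $n$ be a large integer. For $z_i\in[0,n]$, concatenate the $n$ loops $\gamma^i_{s_j}$, where $s_j$ is the point of $[0,1]$ nearest to $z_i-j+1$ and $j=1,\dots,n$. Concatenating these over $i$ gives a family $\gamma_z$ indexed by $Z=[0,n]^m$. A lift of $\tau(\gamma_z)+\nu(z)$ has the form
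$$\mathrm{const}+\sum_iz_iv_i+O(1),$$
where the bound $O(1)$ does not depend on $n$ or $\nu$. For large $n$, Brouwer's fixed point theorem shows that its image contains a unit cube.
\end{proof}

\begin{proposition}\label{loop}
There is $L_0$, independent of $F$, such that every $b\in B$ carries a loop $\gamma_b$ of complexity at most $L_0$ with
$$H_{\gamma_b}=\psi_b\circ T_\alpha\circ\psi_b^{-1}.$$
Here $\psi_b:\T^m\to E_b$ is a diffeomorphism, and the derivatives of $\psi_b^{\pm1}$ of orders $1,\dots,k+1$ are bounded uniformly in $b$ and $F$.
\end{proposition}

\begin{proof}
Identify $E_{b_0}$ with $\T^m$. By Lemma \ref{holo}(iii), for small $\eps_0$ all the maps $T_{\alpha-\tau(\gamma_z)}H_{\gamma_z}$ are $\delta_*$ close to $T_\alpha$ in $C^{k_1}$. They depend continuously on $z$. Theorem \ref{kam} gives
$$H_{\gamma_z}=T_{\tau(\gamma_z)+\nu(z)-\alpha}\circ\psi_z\circ T_\alpha\circ\psi_z^{-1},$$
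with $\nu$ continuous and $|\nu|\le1$. By Lemma \ref{engulf}, the first factor is the identity for some $z$. This proves the claim at $b_0$. For any other $b$, conjugate this loop by a path of bounded complexity from $b_0$ to $b$.
\end{proof}

This is the only place where accessibility of the model is used.

\subsection{Gluing passages}

Fix an integer $t_0\ge2$ such that $3C_0^2\sum_{i\ge1}e^{-\lambda i(t_0-1)}\le1$.

\begin{lemma}\label{glue}
Let $\rho$ be small. Let $\sigma_1,\dots,\sigma_n$ be $\rho$-passages of duration at least $t_0$, each starting where the previous one ends. There is a $2\rho$-passage $\sigma$, from the start of $\sigma_1$ to the end of $\sigma_n$, such that
$$H_\sigma=H_{\sigma_n}\,e_{n-1}\,H_{\sigma_{n-1}}\cdots e_1\,H_{\sigma_1},\qquad\|e_i-\id\|_k\le C\rho^\beta .$$
The passage $\sigma$ does not depend on $F$. Its duration differs from the sum of the durations by at most $n-1$.
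\end{lemma}

\begin{proof}
Suppose that $\sigma_1,\dots,\sigma_i$ have been glued into a passage whose last leg has size at most $2\rho$. Its duration exceeds $i(t_0-1)$. At the junction with $\sigma_{i+1}$, a stable leg is followed by an unstable leg. Replace this pair by the local product path with the same endpoints, whose legs have size at most $3C_0\rho\le1$. This inserts, at the junction, the holonomy $e_i$ of a loop with five short legs. Lemma \ref{holo}(ii) gives the bound on $e_i$.

Next move the new unstable leg backward along the preceding orbit leg, and the new stable leg forward along the following one. By Lemma \ref{holo}(i) the holonomy does not change, and the result is a passage. Its last leg has size at most $\rho+3C_0^2\rho e^{-\lambda t_0}\le2\rho$. Its first leg has grown by at most $3C_0^2\rho e^{-\lambda i(t_0-1)}$, and these increments sum to at most $\rho$.
\end{proof}

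\section{Approximation of paths by orbits}\label{SA}

For small $\theta>0$ we write $R=\theta^{-\eta}$. The proof of Theorem \ref{approx} is an induction on the following statement.
\begin{quote}
$\mathrm P(\theta)$: for every $b\in B$ there is a $\theta^{2/\beta}$-passage $\sigma$ from $b$ to $b$, of duration at least $t_0+1$, with $[H_\sigma]_R\le\theta$.
\end{quote}
Note that the scale attached to $\theta^2$ is $R^2$.

\subsection{From returns to arbitrary paths}

\begin{proposition}\label{imit}
For every $L$ there is $\theta_L>0$, independent of $F$, with the following property. Suppose that $\theta\le\theta_L$ and that $\mathrm P(\theta)$ holds. Then for every path $\gamma$ of complexity at most $L$ there is a $\theta^{(N+1)/\beta}$-passage $\sigma$, with the same endpoints and of duration at least $t_0+1$, such that
$$[H_\gamma^{-1}H_\sigma]_R\le\theta^{3/4}.$$
\end{proposition}

\begin{proof}
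Put $\rho=\theta^{2/\beta}$ and $\rho'=\theta^{(N+1)/\beta}$. Let $n$ be the least integer with $e^{-\lambda n}\le\theta\rho'$. Then $n\le C\log(1/\theta)$, with $C$ independent of $L$.

Call a leg \emph{elementary} if it is an orbit leg of size at most $1$, or a stable or unstable leg of size at most $\rho$. An elementary leg can be absorbed by a passage from $\mathrm P(\theta)$. We attach a stable leg or an orbit leg at the end of such a passage, and an unstable leg at its start. By Lemma \ref{holo}(i), we obtain a $C\rho$-passage of duration at least $t_0$, with the same endpoints as the leg. Its holonomy is that of the leg, composed on one side with a map $e$ such that $[e]_R\le\theta$. This applies in particular to orbit legs of negative time.

Let $\gamma$ run from $b$ to $c$. Let $\gamma'$ be the path from $\vp^nb$ to $\vp^{-n}c$ that goes backward for time $n$, follows $\gamma$, and goes backward for time $n$ again. Replace each stable leg of $\gamma'$ by three legs: forward for time $n$, the image of the leg under $\vp^n$, and backward for time $n$. Treat unstable legs symmetrically. For small $\theta$ the image legs have size at most $\rho$. Cutting the orbit legs into pieces, we obtain a path of at most $C_Ln$ elementary legs whose holonomy is $H_{\gamma'}$.

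Replace each elementary leg by a passage as above, and glue these by Lemma \ref{glue}. The gluing errors satisfy $[e_i]_R\le CR\rho^\beta=CR\theta^2\le\theta$. We get a $C\rho$-passage from $\vp^nb$ to $\vp^{-n}c$. Attach a forward orbit leg of time $n$ at each end, and move the two short legs to the outside. This shrinks them by a factor $C_0e^{-\lambda n}$. The result is a $\rho'$-passage $\sigma$ from $b$ to $c$, of duration at least $t_0+1$.

Without the inserted errors, the holonomy of $\sigma$ would be $F^nH_{\gamma'}F^n=H_\gamma$. There are at most $C_Ln$ errors, each with $[e]_R\le\theta$. Move them all to the fiber $E_b$. This conjugates each one by an error-free partial product. Every such partial product has the form $F^tH_{\gamma''}$, where $|t|\le n$ and $\gamma''$ is an initial part of $\gamma$. By \eqref{growth} and Lemma \ref{holo}(iii), its derivatives of orders $1,\dots,k+1$, and those of its inverse, are at most $C_Le^{C\eps n}$. So (N3) and (N2) give
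$$[H_\gamma^{-1}H_\sigma]_R\le C_L\,n\,e^{C\eps n}\,\theta ,$$
after enlarging the constants. The constant in the exponent does not depend on $L$. Choose $\eps_0$, independently of $L$ and $\theta$, so that $e^{C\eps_0n}\le\theta^{-1/8}$. The right side is then at most $\theta^{3/4}$ for small $\theta$.
\end{proof}

\subsection{Returns near a Diophantine translation}

A map close to $T_\alpha$ need not be conjugate to a translation, and it may have attractors. Nevertheless one of its powers is much closer to the identity than the map is to $T_\alpha$. The proof uses finitely many steps of classical averaging.

\begin{proposition}\label{return}
Let $\theta$ be small enough in terms of $m$. Suppose that $h=T_\alpha\circ(\id+v)$ and $[\id+v]_R\le\theta^{1/2}$. Then there is an integer $q\ge1$ such that
$$[\,h\,e_{q-1}\,h\cdots e_1\,h\,]_{R^2}\le\theta^3$$
for all maps $e_1,\dots,e_{q-1}$ with $\|e_j-\id\|_k\le\theta^{N+1/2}$.
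\end{proposition}

\begin{proof}
Put $K=R^2$. Then $K^{3m+1}=\theta^{-1/10}$, so $CK^{3m+1}\le\theta^{-1/8}$ for every constant $C$ below. Also $R^{2m-k}=\theta^{4N}$.

We construct conjugates $h_i=T_{\omega_i}+v_i$ of $h$, for $0\le i\le4N$, such that
\begin{equation}\label{ind}
\|v_i\|_0\le\theta^{1/2+i/4},\qquad\|v_i\|_k\le R^k\theta^{-i/8},\qquad|\omega_i-\alpha|\le\sum_{j<i}\theta^{1/2+j/4}.
\end{equation}
These bounds hold for $h_0=h$ and $\omega_0=\alpha$. By (N1) they imply $\|v_i\|_1\le1$.

Given $h_i$, write $v_i=\bar v+v'+v''$. Here $\bar v$ is the Haar average, $v'$ collects the Fourier modes with $0<|n|\le K$, and $v''$ is the rest. Then
$$\|v'\|_1\le CK^{m+1}\|v_i\|_0,\qquad\|v''\|_0\le CK^{m-k}\|v_i\|_k .$$
By \eqref{dio} and \eqref{ind}, $\mathrm{dist}(n\cdot\omega_i,\Z)\ge\frac12c_\alpha K^{-m}$ for $0<|n|\le K$. So the equation
$$w(y+\omega_i)-w(y)=v'(y)$$
has a trigonometric polynomial solution with
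\begin{equation}\label{wbound}
\|w\|_{j+1}\le CK^{2m+1}\|v_i\|_j\qquad(0\le j\le k).
\end{equation}
Put $\psi_i=\id+w$, $\omega_{i+1}=\omega_i+\bar v$ and $h_{i+1}=\psi_i^{-1}h_i\psi_i$. A direct computation gives
\begin{align*}
h_i\psi_i(y)-\psi_iT_{\omega_{i+1}}(y)={}&\big(v'(y+w(y))-v'(y)\big)+v''(y+w(y))\\
&+\big(w(y+\omega_i)-w(y+\omega_i+\bar v)\big).
\end{align*}
Since $\psi_i^{-1}$ is $2$-Lipschitz, it follows that
\begin{align*}
\|v_{i+1}\|_0&\le CK^{3m+1}\|v_i\|_0^2+CK^{m-k}\|v_i\|_k\\
&\le\theta^{3/8}\,\theta^{1/2+i/4}+C\theta^{4N-i/8}\le\theta^{1/2+(i+1)/4}
\end{align*}
for $i<4N$. By (N4) and \eqref{wbound}, $\|v_{i+1}\|_k\le CK^{2m+1}\|v_i\|_k\le\theta^{-1/8}\|v_i\|_k$. This proves \eqref{ind}.

Let $\psi=\psi_0\cdots\psi_{4N-1}$ and $\omega=\omega_{4N}$. By \eqref{ind} and (N1),
$$\psi^{-1}h\psi=T_\omega\circ u,\qquad[u]_{R^2}\le C\max\big(R^2\theta^{N+1/2},\,R^{2-k}\theta^{-N/2}\big)\le\theta^N .$$
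Each $w$ above satisfies $\|w\|_0\le\theta^{3/8}$ and $\|w\|_{k+1}\le R^k\theta^{-N/2}$. By interpolation, after rescaling by $R^2$ each $\psi_i$ is $\theta^{1/4}$ close to the identity in $C^{k+1}$. So (N3) applies to $\psi^{\pm1}$ at scale $R^2$, with a bounded $\Lambda$. In particular $[\psi^{-1}e_j\psi]_{R^2}\le CR^2\theta^{N+1/2}\le\theta^N$.

By Dirichlet's theorem there is $1\le q\le\theta^{-4m}$ such that $q\omega$ is $C\theta^4$ close to $\Z^m$. Conjugate the product $he_{q-1}\cdots e_1h$ by $\psi$ and collect the translations. We get $T_{q\omega}$ composed with $2q-1$ maps, each satisfying $[\,\cdot\,]_{R^2}\le\theta^N$. By (N2), this composition satisfies
$$[\,\cdot\,]_{R^2}\le CR^2\theta^4+4q\theta^N\le CR^2\theta^4 .$$
Conjugating back costs a constant factor, and $CR^2\theta^4\le\theta^3$.
\end{proof}

\subsection{The induction}

\begin{proposition}\label{step}
There is $\theta_0>0$, independent of $F$, such that $\mathrm P(\theta)$ implies $\mathrm P(\theta^2)$ for all $\theta\le\theta_0$.
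\end{proposition}

\begin{proof}
Fix $b$, and apply Proposition \ref{imit} to the loop $\gamma_b$ of Proposition \ref{loop}. We get a $\theta^{(N+1)/\beta}$-passage $\sigma$ from $b$ to $b$, of duration at least $t_0+1$. By (N3),
$$h:=\psi_b^{-1}H_\sigma\psi_b=T_\alpha\circ(\id+v),\qquad[\id+v]_R\le C\theta^{3/4}\le\theta^{1/2}.$$
Let $q$ be given by Proposition \ref{return}. Glue $q$ copies of $\sigma$ into a passage $\sigma'$. Its duration is at least $t_0+1$, and its short legs have size at most $2\theta^{(N+1)/\beta}\le\theta^{4/\beta}$.

After conjugation by $\psi_b$, the gluing errors have $C^k$ size at most $C\theta^{N+1}\le\theta^{N+1/2}$. Hence $[\psi_b^{-1}H_{\sigma'}\psi_b]_{R^2}\le\theta^3$. By (N3) again, $[H_{\sigma'}]_{R^2}\le C\theta^3\le\theta^2$.
\end{proof}

\begin{lemma}\label{start}
Fix a small $\theta>0$. If $\eps$ is small enough, then $\mathrm P(\theta)$ holds for every $\eps$-perturbation.
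\end{lemma}

\begin{proof}
Let $\rho>0$ be much smaller than $\theta$. Periodic orbits of $\vp$ are dense, so finitely many of them come very close to every point of $B$. Given $b$, consider the pseudo-orbit formed by the past of $b$, some turns around one of these periodic orbits, and the future of $b$. The shadowing lemma gives a $\rho$-passage from $b$ to $b$. Its duration is at least $t_0+1$ and is bounded independently of $b$.

The model holonomy of this passage is a translation by some $\omega$. Choose $1\le q\le\theta^{-3m}$ such that $q\omega$ is $C\theta^3$ close to $\Z^m$, and glue $q$ copies into a passage $\sigma$. By Lemma \ref{glue} applied to $G$, the map $H^0_\sigma$ is a translation of size at most $C\theta^3+C\theta^{-3m}\rho^\beta$. For small $\rho$ we get $[H^0_\sigma]_R\le\theta/2$ and $2\rho\le\theta^{2/\beta}$.

The complexity of $\sigma$ is bounded independently of $b$. So Lemma \ref{holo}(iii) gives $[H_\sigma]_R\le\theta$ for small $\eps$.
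\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
The constants $\eps_0$ and $\theta_0$ have been chosen independently of $F$. Decrease $\theta_0$ if necessary, and take $\eps\le\eps_0$ so small that Lemma \ref{start} gives $\mathrm P(\theta_0)$. By Proposition \ref{step}, $\mathrm P(\theta)$ holds for all the numbers $\theta=\theta_0^{2^j}$, $j\ge0$. Given $\gamma$ and $\delta$, apply Proposition \ref{imit} with $j$ large.
\end{proof}

\section{Robust transitivity}\label{ST}

\begin{proof}[Proof of Theorem \ref{main}]
Take the model from Proposition \ref{red}, and take $\eps$ so small that Theorem \ref{approx} applies. Let $f$ be close enough to $g$, and let $F$, $E_0$ and $\Pi$ be as in Proposition \ref{red}.

Let $D$ be an open disc in a strong unstable leaf of $f$, and let $V\subset M$ be a nonempty open set. Choose $e\in E_0$ with $\Pi e\in D$. The set $\Pi^{-1}V$ is nonempty and open in $E$. Let $c$ be the base point of one of its elements.

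The map $H_{\gamma_c}$ of Proposition \ref{loop} is conjugate to $T_\alpha$, so all its forward orbits are dense in $E_c$. Follow any path from the base point of $e$ to $c$, and then a suitable power of $\gamma_c$. This gives a path $\gamma$ with $H_\gamma(e)\in\Pi^{-1}V$.

By Theorem \ref{approx} there is a $\delta$-passage $\sigma$, of duration $t\ge1$, with $H_\sigma(e)$ at distance at most $\delta$ from $H_\gamma(e)$. Write $H_\sigma=H^sF^tH^u$, where $H^u$ and $H^s$ are the holonomies of its short legs, and put $e'=H^u(e)$. By Lemma \ref{holo}(ii), $F^te'$ is $C\delta^\beta$ close to $H_\gamma(e)$. So $F^te'\in\Pi^{-1}V$ for small $\delta$. By Lemma \ref{holo}(i) and (ii),
$$d(F^{-s}e,F^{-s}e')\le C\delta^\beta e^{-\beta\lambda s}\qquad(s\ge0).$$
Proposition \ref{red}(b) gives $\Pi e'\in D$ for small $\delta$. Proposition \ref{red}(a) gives $f^n(\Pi e')\in V$ for some $n\ge1$. Thus the forward orbit of $D$ is dense. Every nonempty open set contains such a disc, so $f$ is transitive.
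\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) The generator of the flow is conjugate to $\mathrm{diag}(z,-z)$ with $\mathrm{Re}\,z\ne0$. The compact diagonal circle commutes with the flow, and it acts freely because $\Gamma$ is torsion-free. The quotient is the unit tangent bundle of a closed hyperbolic $3$-manifold, and the quotient flow is its geodesic flow, run at constant speed. The two horospherical subgroups generate $\mathrm{PSL}_2(\C)$, so the flow is accessible. After rescaling time, Theorem \ref{main} applies with $m=2$.

A circle-invariant time change still commutes with the circle. It covers a time change of the geodesic flow, which is a transitive Anosov flow. It is accessible by \cite[Theorem 1.1]{Do}, which states that every smooth time change of an accessible partially hyperbolic homogeneous flow on a compact quotient of a semisimple group is accessible. So Theorem \ref{main} applies again.

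(b) Some power $g^p$ is the identity on $[\mathcal N,\mathcal N]$. It is therefore a torus extension of a hyperbolic toral automorphism. Its stable and unstable subalgebras span the Lie algebra of $\mathcal N$ modulo commutators, so they generate it. Hence $g^p$ is accessible. If $f$ is close to $g$, then $f^p$ is close to $g^p$. So $f^p$ is transitive by Theorem \ref{main}, and therefore so is $f$.
\end{proof}

\end{document}
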